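# Bounded solutions to nonlinear wave equations are globally stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider large solutions of $\Box w=\mathcal N(\partial w)$ in $\mathbb R^{3+1}$, where $\mathcal N$ is a null form plus arbitrary terms of order at least four. The stability theorems of S. Alinhac and S. Yang assume that the given solution decays. We show that for these equations no decay needs to be assumed. Every global solution that stays bounded in a fixed unweighted Sobolev norm scatters and is stable, and it decays at the linear rate if its data are in $C_0^\infty$. For systems with quartic derivative nonlinearities, every bounded solution resolves into traveling waves along a sequence of times. No smallness, symmetry or conservation law is used. The main step is a rigidity theorem: a solution that is compact modulo translations is a traveling wave.

## 1. Introduction

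This paper is about large solutions of the Cauchy problem
$$\Box w=\mathcal N(\partial w),\qquad (w,\partial_tw)|_{t=0}=(w_0,w_1)\tag{1}$$
for a real function $w$ on $\mathbb R^{3+1}$. Here $\Box=\partial_t^2-\Delta$ and $\partial=(\partial_t,\nabla)$. The nonlinearity is smooth, and
$$\mathcal N(p)=A^{\alpha\beta}p_\alpha p_\beta+O(|p|^4)\quad\text{as }p\to0,\tag{2}$$
where the quadratic form vanishes on null covectors. Nothing is assumed for large $p$.

Small localized solutions are global, by Christodoulou [5] and Klainerman [17]. Alinhac [3] asked when a given large global solution $\Phi$ is stable. For quasilinear equations with the null condition he proved stability when
$$|\Gamma^k\partial\Phi|\le C_k(1+t)^{-1}(1+|t-|x||)^{-1/2}\tag{3}$$
for $|k|\le7$. Here $\Gamma$ runs over the translations, the Lorentz fields and the scaling field. Yang [20] proved stability for (1) under weaker decay conditions. For smooth $\mathcal N$, the structural hypothesis of [20, Theorem 1] amounts to (2). Luk and Oh [19] proved a theorem of the same type for the Einstein equations.

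In all these works the decay of $\Phi$ is a hypothesis, and it is hard to check for a large solution. We show that for (1) it follows from boundedness.

**Definition 1.** A *solution* on an interval $I$ is a function $w\in C(I;\dot H^1)$ with $\partial w\in C(I;H^2)$ that satisfies the equation, where $\dot H^1\subset L^6(\mathbb R^3)$. It is *$M$-bounded* if $\sup_{t\in I}\|\partial w(t)\|_{H^2}\le M$, and *bounded* if this holds for some $M$.

**Theorem 1.** *Assume (2). For every $M$ there are $\epsilon_0>0$ and $C$, depending only on $M$ and $\mathcal N$, such that every $M$-bounded solution $\Phi$ of (1) on $[0,\infty)$ has the following properties.*

1. *Scattering. We have $\int_0^\infty\|\partial\Phi(t)\|_{L^\infty}^3dt\le C$, and there is a free wave $\Phi_+$ with $\|\partial(\Phi-\Phi_+)(t)\|_{H^2}\to0$ as $t\to\infty$.*
2. *Global stability. If $\|\partial(w-\Phi)(0)\|_{H^2}=\epsilon\le\epsilon_0$, then the solution $w$ exists for all $t\geq 0$ and $\sup_{t\ge0}\|\partial(w-\Phi)(t)\|_{H^2}\le C\epsilon$.*
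3. *Pointwise decay. If the data of $\Phi$ are in $C_0^\infty$, then (3) holds for every $k$, with $C_k$ depending on $\Phi$.*

**Remark 1.** Conversely, a solution with $C_0^\infty$ data that obeys (3) is bounded, by the change of unknown below, estimate (5) and Gronwall's inequality. So for such data boundedness and sharp decay are equivalent. Part 2 also shows that the data of bounded global solutions form an open set.

**Remark 2.** Global existence alone does not give stability. Let $\Box w=f(\partial_tw)$, where $f$ is smooth, vanishes near $0$, and equals the identity outside $[-1,1]$. Take data $(0,\lambda g)$ with $g\in C_0^\infty$ radial and $\int g>0$.

All these solutions are global. Indeed, $f'$ is bounded, so $\partial w\in L^\infty_{\rm loc}H^1$. The radial endpoint Strichartz estimate [18] then gives $\partial_tw\in L^2_{\rm loc}L^\infty$, which propagates the $H^2$ norm of $\partial w$.

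The function $I(t)=\int\partial_tw\,dx$ satisfies $I'\ge I-C(1+t)^3$, so the solution is unbounded for large $\lambda$. By Theorem 1 there is a least $\lambda>0$ for which it is unbounded. That solution is global, and it is unstable because all smaller $\lambda$ give bounded solutions.

The null form in (2) equals $\kappa((\partial_tw)^2-|\nabla w|^2)$ for a constant $\kappa$. Nirenberg's substitution $u=(1-e^{-\kappa w})/\kappa$ removes it (take $u=w$ if $\kappa=0$). This reduces (1) to a scalar equation of the form
$$\Box u=G(u,\partial u),\qquad G\text{ smooth and vanishing to fourth order at }\partial u=0.\tag{4}$$
From now on $u$ may have any finite number of real components. A *traveling wave* is a solution $Q(x-\ell t)$ with $|\ell|<1$. We say that $u$ *scatters* if $\int_0^\infty\|\partial u\|_{L^\infty}^3dt<\infty$.

**Theorem 2.** *Let $u$ be a bounded solution of (4) on $[0,\infty)$. There are nonzero traveling waves $U_1,\dots,U_J$, times $t_n\to\infty$, and points $x_{j,n}$ with $|x_{i,n}-x_{j,n}|\to\infty$ for $i\ne j$, such that*
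$$\Big\|\partial u(t_n)-\sum_{j=1}^J\partial U_j(0,\cdot-x_{j,n})\Big\|_{L^q}\to0\qquad(2<q\le\infty).$$
*Here $J\ge1$ unless $u$ scatters.*

Free radiation tends to zero in these norms, so it does not appear. Both theorems rest on the next one. A bounded solution $U$ on $\mathbb R$ is *compact* if $\{\partial U(t,x(t)+\cdot):t\in\mathbb R\}$ is precompact in $L^2$ for some function $x(t)$.

**Theorem 3.** *Every compact solution of (4) is a traveling wave.*

**Remark 3.** Systems can have nonzero traveling waves. Let $\varphi$ be smooth and equal to $1/|x|$ for $|x|\ge1$. Let $\chi_j$ be a cutoff equal to $1$ for $|x|\le j$ and to $0$ for $|x|\ge j+1$. For $Q=(\varphi,\chi_2|x|^2,\chi_1x_1)$, the map $\nabla Q$ is a closed embedding into $\mathbb R^9\setminus\{0\}$, and $\Delta Q$ has compact support. Hence $-\Delta Q=G(\nabla Q)$ for a smooth $G$ that vanishes near $0$.

**Remark 4.** We do not treat cubic terms in $\mathcal N$, quadratic terms in systems, or quasilinear equations. Theorem 2 makes no claim for $q=2$ or for other sequences of times.

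Scattering of bounded solutions has been studied for power nonlinearities and for equivariant wave maps [7, 8, 11, 15], following Kenig and Merle [14]. Duyckaerts, Kenig and Merle [10] showed in great generality that a bounded solution which does not scatter has a compact solution among its limits. For the energy-critical wave equation, sequential soliton resolution is due to Duyckaerts, Jia, Kenig and Merle [9]. Chen, Holmer and Shen [4] recently proved that solutions of $\Box u=u^5$ in $\mathbb R^{3+1}$ with the compactness property are traveling waves. All these equations are Hamiltonian. We know of no earlier result of this kind for the class (1) or (4).

The main difficulty is that (4) has no energy, momentum, center of mass or Morawetz identity. A priori, a compact solution could accelerate, wander, or move at the speed of light. We exclude motion at the speed of light by causality. We then attach to the solution a sequence of conserved quantities, which are multipole moments taken modulo polynomials. If all of them vanish, the solution decays rapidly, and it is zero by unique continuation. If one of them does not vanish, the boundedness of the next moment forces the center to move along a straight line.

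Several ingredients have earlier sources. Section 3 adapts the minimal element argument of [10, 14]. The use of Duhamel's formula from both time infinities is as in [8, 15]. The polynomial conditions on moments are those of Helgason's range theorem for the Radon transform [12]. Expansions of nonradiative solutions at infinity appear in other settings in [1, 6]. The Carleman weight is that of Alexakis, Schlue and Shao [2].

Section 2 contains the small amplitude estimates. Section 3 produces a compact solution, and Section 4 shows that it is subluminal and decays in space. Section 5 proves a rigidity result for linear waves. The theorems are proved in Section 6.

## 2. Notations and Preliminaries

Let $u$ be an $M$-bounded solution of (4). We write $v=\partial u$, $G=G(u,v)$ and $\|\cdot\|_q=\|\cdot\|_{L^q(\mathbb R^3)}$. Implicit constants may depend on $M$ and on the nonlinearity. The equation is locally well posed in the class of Definition 1, and a solution continues as long as it is bounded.

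The functions $u$ and $v$ are bounded. Since $v$ is bounded in $H^2$ and $\partial_tv$ in $H^1$, the function $v$ is uniformly $C^{1/2}$ in spacetime. Using $\|\nabla v\|_4^2\lesssim\|v\|_\infty\|v\|_{H^2}$ we have
$$|G|\lesssim|v|^4,\qquad|\partial G|\lesssim|v|^3(|v|+|\partial v|),\qquad\|G\|_{H^2}\lesssim\|v\|_\infty^3\|v\|_{H^2}.\tag{5}$$
The constants in (5) depend on $u$ only through the suprema of $|u|$ and $|v|$.

Let $E$ be $\mathbb R^3$, a half-space, or the exterior of a ball. If $|v|=h$ at a point of $E$, then $|v|\ge h/2$ on a half-ball in $E$ of radius comparable to $h^2$. Hence
$$\|v(t)\|_{L^\infty(E)}^{q+6}\lesssim\int_E|v(t)|^q\,dx.\tag{6}$$

We write $u_n\to U$ if $u_n$ and $\partial u_n$ converge locally uniformly. Every sequence of $M$-bounded solutions has a subsequence that converges to an $M$-bounded solution on the limiting interval. The $L^2$ and $L^\infty$ norms of $\partial u(t)$ are lower semicontinuous under this convergence.

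Put $\mu(u;I)=\int_I\|v(t)\|_\infty^3dt$. For a free wave $L$ we use the Strichartz estimates [13]
$$\|L\|_{L^{9/4}_tL^{54}_x}\lesssim\|\partial L(0)\|_2,\qquad\|\partial L\|_{L^3_tL^\infty_x}\lesssim\|\partial L(0)\|_{H^{3/2}}.\tag{7}$$
The second follows from the $L^3_tL^6_x$ estimate and Sobolev embedding. If $L$ has the same data as $u$ at some time of $I$, then (5), (7) and Duhamel's formula give
$$\big|\mu(u;I)^{1/3}-\|\partial L\|_{L^3(I;L^\infty)}\big|\lesssim\mu(u;I).\tag{8}$$

**Lemma 1.** *Let $u$ be $M$-bounded on $I=[t_0,t_1]$. Let $D\subset I\times\mathbb R^3$ be the whole strip, or a set $\{x\cdot\omega>t+s\}$ with $\omega\in S^2$, or a set $\{|x-y|>R+t-t_0\}$ with $R>0$. Let $D_t$ be its time slices and put $m(t)=\|v(t)\|_{L^\infty(D_t)}$. There is $\epsilon_1>0$ such that the following hold, with constants independent of $I$ and $D$.*

*(a) If $m\le\epsilon\le\epsilon_1$ on $I$, then $\int_Im^3\lesssim\epsilon^{1/2}$ and $\|v(t)\|_{L^2(D_t)}\le2\|v(t_0)\|_{L^2(D_{t_0})}$.*

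*(b) For every $\epsilon>0$ there is $\eta>0$ such that $\|v(t_0)\|_{L^2(D_{t_0})}\le\eta$ implies $m\le\epsilon$ on $I$.*

*The same statements hold with time reversed.*

*Proof.* The set $D$ contains the backward cone of each of its points, down to time $t_0$. So in $D$ the function $v$ agrees with the solution of $\Box\tilde v=1_D\,\partial G$ that has the same data. By (5), $\|1_D\partial G(t)\|_2\lesssim m(t)^3$. Inequality (6) with $q=54$ and the first estimate in (7) give
$$\int_Im^{5/2}\lesssim\int_I\|v(t)\|_{L^{54}(D_t)}^{9/4}dt\lesssim\Big(1+\int_Im^3\Big)^{9/4}.$$
Also $\int m^3\le\epsilon^{1/2}\int m^{5/2}$. Continuity in $t_1$ yields $\int m^3\lesssim\epsilon^{1/2}$ for small $\epsilon$. By the energy inequality in $D$, the $L^2$ norm grows by at most the factor $\exp(C\int m^3)\le2$. This proves (a).

For (b), assume $\epsilon\le\epsilon_1$. As long as $m\le\epsilon$, part (a) and (6) with $q=2$ give $m\lesssim\eta^{1/4}$. Since $m$ is continuous, (b) follows. ∎

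If $u$ scatters, then $G\in L^1H^2$, so $\partial u$ is asymptotic in $H^2$ to the gradient of a free wave. Also $\|v(t)\|_\infty\to0$, by uniform continuity. If $u$ does not scatter, Lemma 1 gives
$$\|v(t)\|_2\ge\eta_0\quad\text{for all }t,\qquad\eta_0=\eta_0(M)>0.\tag{9}$$

## 3. Concentration Compactness

**Proposition 1.** *Let $u$ be a bounded solution on $[0,\infty)$ that does not scatter. There are points $X_n=(t_n,x_n)$ with $t_n\to\infty$ such that $u(X_n+\cdot)$ converges to a nonzero compact solution.*

We first extract a limit that does not scatter.

**Lemma 2.** *Let $u_n$ be $M$-bounded on $[0,T_n]$, with $\mu(u_n;[0,T_n])\to\infty$. Along a subsequence there are $X_n=(t_n,x_n)$ such that $t_n\ge0$, $T_n-t_n\to\infty$, the numbers $\mu(u_n;[0,t_n])$ are bounded, and $u_n(X_n+\cdot)$ converges to a solution that does not scatter.*

*Proof.* Fix a small $\epsilon\le\epsilon_1$, and call a point *large* if $|\partial u_n|\ge\epsilon$ there. We construct points $X_n^j=(t^j_n,x^j_n)$ and radii $R_j$ inductively.

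Let $X_n^j$ be an earliest large point outside the open spacetime balls with centers $X_n^i$ and radii $R_i$, $i<j$. These balls occupy a bounded number of bounded time intervals. Apply Lemma 1(a) on the complementary intervals. It shows that $X_n^j$ exists for large $n$ and that $\mu(u_n;[0,t_n^j])$ is bounded. Hence $T_n-t_n^j\to\infty$.

Along a subsequence, $t_n^j\to a_j\in[0,\infty]$ and $u_n(X_n^j+\cdot)\to U^j$. If $U^j$ does not scatter, we are done. Otherwise choose $R_j$ so that $|\partial U^j(X)|<\epsilon$ whenever $X=(t,x)$ has $t\ge0$ and $|X|\ge R_j$, and continue.

We show that the process stops. For $i<j$ we have $t_n^i\le t_n^j$, so the choice of $R_i$ forces $|X_n^j-X_n^i|\to\infty$. Consequently $|\partial U^j|\le\epsilon$ for $-a_j<t<0$. Moreover $\|\partial U^j(0)\|_2\gtrsim\epsilon^4$ by (6).

Consider the Hilbert space of finite energy free waves, with inner product $\langle L,h\rangle=\int\partial L\cdot\partial h\,dx$. Let $L_n$ be the free wave with the data of $u_n$ at time $0$. Let $g^j$ be a subsequential weak limit of $L_n(X_n^j+\cdot)$. For a free wave $h$ with $C_0^\infty$ data,
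$$\int\partial u_n(t^j_n,x_n^j+x)\cdot\partial h(0,x)\,dx=\langle L_n(X_n^j+\cdot),h\rangle+\int_{-t_n^j}^0\int G(u_n,\partial u_n)(X_n^j+\cdot)\cdot\partial_th\,dx\,dt.$$
We have $\|\partial h(t)\|_\infty\lesssim_h|t|^{-1}$ and $\|G\|_1\lesssim\|v\|_\infty^2$. So by Hölder's inequality the times $t<-R$ contribute $O_{h,j}(R^{-2/3})$, uniformly in $n$. We may therefore pass to the limit. Using Lemma 1(a) backward from time $0$, we obtain
$$\|\partial U^j(0)\|_2\le\|g^j\|+\int_{-a_j}^0\|G(U^j,\partial U^j)\|_2\,dt\le\|g^j\|+C\epsilon^{1/2}\|\partial U^j(0)\|_2 .$$
For small $\epsilon$ this gives $\|g^j\|\gtrsim\epsilon^4$.

Translations by $X$ are unitary on this Hilbert space and tend weakly to $0$ as $|X|\to\infty$. Bessel's inequality therefore gives $\sum_j\|g^j\|^2\le M^2$, which bounds the number of steps. ∎

*Proof of Proposition 1.* Let $\mathcal H$ be the set of all limits of $u(X_n+\cdot)$ with $t_n\to\infty$. Its elements are $M$-bounded solutions on $\mathbb R$. It is closed under translations and limits. By Lemma 2, applied to $u(n+\cdot)$, some element of $\mathcal H$ does not scatter. Put
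$$E_c=\inf\Big\{\sup_{t\ge0}\|\partial U(t)\|_2^2:\ U\in\mathcal H\text{ does not scatter}\Big\}.$$
Lemma 2, applied to a minimizing sequence, shows that the infimum is attained by some $U$.

Let $s_n\to\infty$, and apply Lemma 2 to $U(s_n+\cdot)$. Along a subsequence we get $X_n=(t_n,x_n)$ with $t_n\ge s_n$ and $\mu(U;[s_n,t_n])$ bounded. The solutions $U_n=U(X_n+\cdot)$ converge to some $U'\in\mathcal H$ that does not scatter.

*We claim that $\partial U_n(t)\to\partial U'(t)$ in $L^2$ for every $t$.* Fix $t$ and a small $\eta$. By the definition of $E_c$, there are $\tau\ge t$ and $R$ with
$$\int_{|x|<R}|\partial U'(\tau)|^2dx>E_c-\eta^2.$$
For large $n$ we have $\|\partial U_n(\tau)\|_2^2\le E_c$, and hence $\|\partial U_n(\tau)\|_{L^2(|x|>R)}\le\eta$. Lemma 1, used backward, gives $\|\partial U_n(t)\|_{L^2(|x|>R+\tau-t)}\le2\eta$. The claim follows. By interpolation the convergence also holds in $H^{3/2}$, and it is uniform in $x$.

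*Next, $t_n-s_n$ is bounded.* Otherwise $\mu(U';(-\infty,0])<\infty$ by Fatou's lemma. By (8), for large $T$ the free wave with the data of $U'$ at time $-T$ has gradient as small as we like in $L^3((-\infty,-T];L^\infty)$. By the claim and (7), the same is true for $U_n$ when $n$ is large. Now (8) and a continuity argument give $\mu(U_n;(-\infty,-T])\le1$. This contradicts $\mu(U;[0,t_n-T])\to\infty$.

Since $\partial U$ is Lipschitz in time with values in $L^2$, a subsequence of $\partial U(s_n,x_n+\cdot)$ converges in $L^2\cap L^\infty$. The limit is nonzero by (9), and it vanishes at infinity. Let $x(t)$ be a maximum point of $|\partial U(t,\cdot)|$. Then $x(s_n)-x_n$ is bounded along this subsequence. Hence $K=\{\partial U(t,x(t)+\cdot):t\ge0\}$ is precompact in $L^2$, and $0\notin\overline K$.

By the claim, each $\partial U'(t)$ is a strong limit of translates of elements of $K$. It is therefore a translate of an element of $\overline K$. So $U'$ is compact and nonzero. ∎

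## 4. Decay of Compact Solutions

We call $W$ *nonradiative* if $\int\partial W(t)\cdot\partial h(t)\,dx\to0$ as $t\to\pm\infty$ for every finite energy free wave $h$. In this section and the next, constants may depend on the solution.

**Proposition 2.** *Let $U$ be a nonzero compact solution. Then $U$ and each $\partial_\alpha U$ are nonradiative. The function $x(t)$ can be chosen Lipschitz with a constant $c_0<1$, and*
$$|\partial U|\lesssim d^{-1},\qquad d(t,x)=1+|x-x(t)|.\tag{10}$$

Put $v=\partial U$. By interpolation and the equation, the translates of $\partial v(t)$ are also precompact in $L^2$. For $h$ with $C_0^\infty$ data, $\partial h(t)$ is bounded in $L^2$ and tends to $0$ uniformly. By density, $U$ and $\partial_\alpha U$ are nonradiative.

### 4.1 Subluminal motion

By Lemma 1, $\inf_t\|v(t)\|_2>0$, since otherwise $U=0$. After changing $x(t)$ by a bounded amount, we may assume that $|v(t,x(t))|\ge2\epsilon$ for all $t$, with a fixed $\epsilon\in(0,\epsilon_1]$. By compactness and Lemma 1(b) there is $R$ such that, for every $t_0$,
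$$|v|\le\epsilon\quad\text{on}\quad\{|x-x(t_0)|>R+|t-t_0|\}.\tag{11}$$
In particular $|x(t)-x(t_0)|\le|t-t_0|+R$.

Fix $\omega\in S^2$ and put $H_s=\{x\cdot\omega>t+s\}$. Suppose that $|v|\le\epsilon$ on $H_s$ during a time interval $I$. Let $m(t)$ be the supremum of $|v(t)|$ on the slice of $H_s$. By Lemma 1(a), $\int_Im^3\lesssim1$.

Since $m$ is uniformly continuous, the set $\{m>\epsilon/2\}$ is covered by $N$ unit intervals, with $N$ independent of $I$, $s$ and $\omega$. So $m\le\epsilon/2$ on a subinterval of length at least $(|I|-N)/(N+1)$. By Hölder continuity, $|v|\le\epsilon$ on $H_{s-\delta}$ during that subinterval, for a fixed $\delta>0$.

By (11), we can start this argument with $s=x(t_0)\cdot\omega-t_0+R$ and $I=[t_0,t_0+T_0]$. Take $T_0$ so large, independently of $t_0$ and $\omega$, that it can be repeated $\lceil(2R+1)/\delta\rceil$ times. We find a time $t\in I$ at which $(t,x(t))\notin H_{s-2R-1}$, that is,
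$$x(t)\cdot\omega\le x(t_0)\cdot\omega+t-t_0-R-1.$$
From this time to $t_0+T_0$, the center moves by at most $t_0+T_0-t+R$. As $\omega$ is arbitrary,
$$|x(t_0+T_0)-x(t_0)|\le T_0-1.$$
Replace $x(t)$ by its piecewise linear interpolant at the times $T_0\mathbb Z$. This changes it by a bounded amount and makes it Lipschitz with constant $c_0=1-1/T_0$. After increasing $R$, (11) still holds.

### 4.2 Pointwise decay

Fix $X=(t,y)$. Let $m_X(\tau)$ be the supremum of $|v(t-\tau,z)|$ over the shell $\tau\le|z-y|\le\tau+1$. We apply Kirchhoff's formula to $\Box v=\partial G$. The source at time $t-\tau$ contributes at most $\tau^{-1}\int_{|z-y|=\tau}|\partial G|$.

For $\tau\ge1$, the surface integral is bounded by the integral of $|\partial G|+|\nabla\partial G|$ over the shell. This is $\lesssim m_X(\tau)^2$, because
$$|\partial G|+|\nabla\partial G|\lesssim|v|^2\big(|v|^2+|\partial v|^2+|\nabla\partial v|^2\big).$$
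For $\tau\le1$, the surface integral is $\lesssim\tau\,m_X(\tau)^3$, by (5) and the trace bound $\|f\|_{L^2(|z-y|=\tau)}\lesssim\|f\|_{H^1}$. So the Duhamel integral from any earlier time is bounded by a constant times
$$\int_0^\infty\frac{m_X(\tau)^2}{1+\tau}\,d\tau.\tag{12}$$
Since $v$ is nonradiative, $v(t)$ is the weak limit of these Duhamel integrals. Thus a bound for (12) on an open set of points $y$ also bounds $|v|$ there.

Let $r=|y-x(t)|$. The function $\phi(\tau)=|y-x(t-\tau)|-\tau$ decreases at a rate between $1-c_0$ and $1+c_0$. It has a single zero $\tau_*\ge r/2$. On the shell with parameter $\tau$,
$$|z-x(t-\tau)|\ge(1-c_0)|\tau-\tau_*|-1.\tag{13}$$

Choose $B$ with $(1-c_0)B>R+1$. The shells with $\tau\le\tau_*-B$ lie in the region (11) with $t_0=t-\tau_*+B$. The shells with $\tau\ge\tau_*+B$ lie in the region (11) with $t_0=t-\tau_*-B$. So Lemma 1(a) gives, uniformly in $X$,
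$$\int_0^\infty m_X^3\,d\tau\lesssim1.\tag{14}$$

Let $S(r)$ be the supremum of $|v(t,x)|$ over all $(t,x)$ with $|x-x(t)|\ge r$. By compactness and (6), $S(r)\to0$. For large $r$, split (12) into two parts.

* On $|\tau-\tau_*|\le r/4$ we have $\tau\ge r/4$. By (14) and Hölder's inequality, this part is $\lesssim r^{-2/3}$.
* Elsewhere, (13) gives $m_X\le S(cr)$ for a fixed $c\in(0,1)$. By (14), this part is $\lesssim S(cr)^2\log(2+T)+T^{-2/3}$ for every $T$. With $T=S(cr)^{-3}$, it is $\lesssim S(cr)^{3/2}$.

Therefore $S(r)\le Cr^{-2/3}+CS(cr)^{3/2}$. For large $r$ the last term is at most $\frac c2S(cr)$, and iteration gives $S(r)\lesssim r^{-2/3}$.

Now (13) gives $\int m_X^2\lesssim1$, so the first part is in fact $\lesssim r^{-1}$. The second part is also $\lesssim r^{-1}$. This proves (10) and completes the proof of Proposition 2. ∎

## 5. Nonradiative Linear Waves

Let $x(t)$ be Lipschitz with constant $c_0<1$, and define $d$ as in (10). Throughout this section $W\in C(\mathbb R;\dot H^1)$ is nonradiative, $\partial W$ is continuous and bounded in $L^2$, and
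$$\Box W=F,\qquad|F|\lesssim d^{-3}\big(|\partial W|+d^{-1}|W|\big).\tag{15}$$

**Proposition 3.** *Suppose that $W\ne0$. Then $x(t)=\ell t+O(1)$ for some $|\ell|\le c_0$. Moreover, the averages $T^{-1}\int_0^T\partial W(s,\cdot+s\ell)\,ds$ do not tend to $0$ in $L^2$ as $T\to\infty$.*

We say that $W$ *has order* $a\ge0$ if $\sup_t\|d^a\partial W(t)\|_2<\infty$. It has order $0$ by assumption. If it has order $a$, Hardy's inequality bounds $\|d^{a-1}W\|_2$, and hence
$$\sup_t\|d^{a+3}F(t)\|_2<\infty,\qquad\sup_t\|d^\beta F(t)\|_1<\infty\quad(\beta<a+\tfrac32).\tag{16}$$

Let $\Pi_{\le\lambda}$ be a smooth radial cutoff to frequencies $|\xi|\lesssim\lambda$, and put $\Pi_{>\lambda}=1-\Pi_{\le\lambda}$.

### 5.1 High frequencies

**Lemma 3.** *Suppose that $W$ has order $a$, and let $0<\theta<1$. For large $R$ and $\lambda=R^{\theta-1}$,*
$$\sup_t\|\Pi_{>\lambda}\partial W(t)\|_{L^2(R\le d\le2R)}\lesssim R^{-a-2}.$$

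*Proof.* We may take $t=0$ and $x(0)=0$. Put $z=(\partial_t+i|D|)W$. Since $W$ is nonradiative,
$$z(0)=-\int_0^{\pm\infty}e^{-it|D|}F(t)\,dt\tag{17}$$
as a weak limit, for either sign.

Cover the annulus by $O(1)$ balls of radius $cR$, and partition the frequency directions into $O(1)$ caps of radius $c$. The small constant $c$ will depend only on $c_0$. It suffices to estimate $b(D)\Pi_{>\lambda}z(0)$ on one such ball, with center $y_0$. Here $b$ is smooth away from $0$, homogeneous of degree $0$, and supported in a cap with center $\omega_0$.

The curve $y(t)=y_0-t\omega_0-x(t)$ satisfies $|y(0)|\ge R/2$ and
$$(1-c_0)|t-s|\le|y(t)-y(s)|\le2|t-s|.$$
We claim that $|y(t)|\ge4c(R+|t|)$ on at least one of the half-lines $\pm t\ge0$. If this failed at $t_-\le0\le t_+$, the lower bound would give $t_+-t_-\lesssim cR$. The upper bound would then give $|y(0)|\lesssim cR$, which is false for small $c$. We use (17) on such a half-line.

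By (16), the part of $F(t)$ in the region $d>c(R+|t|)$ has $L^2$ norm $\lesssim(R+|t|)^{-a-3}$. It contributes $O(R^{-a-2})$.

For $x'$ in the remaining region, $x$ in the ball, and $\omega$ in the cap, we have $|x-x'-t\omega|\ge c(R+|t|)$. Integrate by parts in each dyadic frequency shell. The kernel of $b(D)\Pi_{>\lambda}e^{-it|D|}$ at $(x,x')$ is then $O\big(\lambda^3(\lambda(R+|t|))^{-N}\big)$ for every large $N$. Since $\|F(t)\|_1\lesssim1$ and $\lambda R=R^\theta$, this part contributes less than any negative power of $R$. ∎

### 5.2 Low frequencies

For $Y=(t,y)$ and $\omega\in S^2$, put $\sigma(Y)=t+y\cdot\omega$. For a point $p=(t,x(t))$ of the curve and for $\rho\in\mathbb R\setminus\{0\}$, put
$$Z_p(\rho,\omega)=\int(\partial_tW+i\rho W)(t,x(t)+y)\,e^{-i\rho y\cdot\omega}\,dy.$$
This is understood as an element of $L^2(\rho^2d\rho\,d\omega)$. For two points $p,q$ of the curve, with times $t_p,t_q$, the equation gives
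$$e^{-i\rho\sigma(q)}Z_q-e^{-i\rho\sigma(p)}Z_p=\int_{t_p}^{t_q}\!\int F\,e^{-i\rho\sigma}\,dy\,dt.\tag{18}$$
Since $W$ is nonradiative, $e^{-i\rho\sigma(q)}Z_q$ tends weakly to $0$ as $t_q\to\pm\infty$.

Let $\mathcal P_j\subset L^\infty(S^2)$ consist of the restrictions of complex polynomials of degree at most $j$, and let $\mathcal P_{-1}=\{0\}$. For vector valued functions this is meant componentwise.

**Lemma 4.** *Suppose that $W$ has order $a$, and let $-1\le\gamma<a+\frac12$. For $|\rho|\le1$,*
$$Z_p(\rho,\omega)=\sum_{-1\le j<\gamma}\rho^jb_j(p,\omega)+O(|\rho|^\gamma),\tag{19}$$
*where the coefficients and the error are bounded uniformly in $p$ and $\omega$. Moreover,*
$$b_j(q)\equiv\sum_{l=0}^{j+1}\frac{(i\sigma(q-p))^l}{l!}\,b_{j-l}(p)\pmod{\mathcal P_j}.\tag{20}$$
*If $b_j(p)\in\mathcal P_j$ for all $j<\gamma$ at one point $p$, then $W$ has every order less than $\gamma+\frac32$.*

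*Proof.* Translate $p$ to the origin. The function $t\mapsto\sigma(t,x(t))$ increases at rate at least $1-c_0$, so it takes each value $s$ at a unique time $t_s$. On the slab $|\sigma-s|\le1$ we have $d\gtrsim1+|t-t_s|$. By (16) with $\beta=5/4$,
$$\sup_{s,\omega}\int_{|\sigma-s|\le1}|F|\,dY<\infty.$$
So the image $h_\omega$ of the measure $F\,dY$ under $\sigma$ has uniformly bounded mass on unit intervals.

Test (18) with a function in $C_0^\infty((\mathbb R\setminus\{0\})\times S^2)$, and send the two endpoints to $\pm\infty$. The slab bound justifies the limit. For almost every $\omega$, it follows that the Fourier transform of $h_\omega$ is supported at $\rho=0$. Thus $h_\omega$ is a polynomial, and by the slab bound it is a constant $c(\omega)$, with $c\in L^\infty$.

Now send only one endpoint to $+\infty$. This gives $Z_p=-\int_{t>0}Fe^{-i\rho\sigma}dY$ as distributions on $\rho\ne0$. The integral over the half-space $\{\sigma>0\}$ equals $c(\omega)/(i\rho)$ there. Hence
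$$Z_p(\rho,\omega)=\frac{i\,c(\omega)}{\rho}-\int\big(1_{t>0}-1_{\sigma>0}\big)F\,e^{-i\rho\sigma}\,dY.$$
On the support of the last integrand we have $|y|\ge|t|$, and therefore $d\gtrsim1+|Y|$. By (16), with $\max(\gamma,0)+1<\beta<a+\frac32$, the integral of $(1+|Y|)^{\max(\gamma,0)}|F|$ over this support is uniformly bounded. Taylor's formula gives (19).

To prove (20), multiply (18) by $e^{i\rho\sigma(q)}$ and expand in $\rho$. The coefficient of $\rho^j$ on the right is a multiple of $\int_{t_p}^{t_q}\int F\,\sigma(Y-q)^j\,dY$. It is finite by (16), and it belongs to $\mathcal P_j$.

Finally, suppose that $b_j(p)\in\mathcal P_j$ for $j<\gamma$. By (20) this holds at every point of the curve. At $\xi=\rho\omega$, the Fourier transforms of the recentered functions $\partial_tW$ and $\nabla W$ are
$$\tfrac12\big(Z_p(\rho,\omega)+Z_p(-\rho,-\omega)\big)\quad\text{and}\quad\tfrac12\,\omega\big(Z_p(\rho,\omega)-Z_p(-\rho,-\omega)\big).$$
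In each expression, the coefficient of $\rho^j$ is a sum of monomials in $\omega$ whose degrees are at most $j$ and have the parity of $j$. So for $|\xi|\le1$ each transform is a polynomial in $\xi$ with bounded coefficients, plus $O(|\xi|^\gamma)$.

Apply $\Pi_{\le\lambda}$ with $\lambda=R^{\theta-1}$. On $R\le d\le2R$, the polynomial contributes less than any negative power of $R$. The error has $L^2$ norm $O(\lambda^{\gamma+3/2})$. Together with Lemma 3, this gives
$$\sup_t\|\partial W(t)\|_{L^2(R\le d\le2R)}\lesssim R^{-a-2}+R^{-(1-\theta)(\gamma+3/2)}.$$
Since $\gamma+\frac32<a+2$ and $\theta$ is arbitrary, the last assertion follows by summing over dyadic $R$. ∎

### 5.3 Unique continuation

The next lemma is a form of the theorem of [2]. We give a proof because $W$ need not be $C^2$.

**Lemma 5.** *If $W$ has every order, then $W=0$.*

*Proof.* Place any point of the curve at the origin, and put $r=|x|$. On $\Omega=\{(r+1)^2-t^2>1\}$ we have $|t|<r+1$ and $d\ge(1-c_0)(1+r)$. So $W$ and $\partial W$ are in $L^2(\Omega)$ with any polynomial weight.

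Introduce coordinates $(y,\tau,\omega)$ on $\Omega$ by
$$r+1=e^y\cosh\tau,\qquad t=e^y\sinh\tau,\qquad y>0.$$
For $\psi=rW$, the equation becomes
$$P\psi:=(\partial_y^2-\partial_\tau^2+V\Delta_\omega)\psi=-e^{2y}rF,\qquad V=e^{2y}/r^2,\qquad\partial_yV=-2V/r.$$
Fix $y_0>0$ and work in $y\ge y_0$, where $r\gtrsim e^y$. Put
$$e[\psi]=|\psi_y|^2+|\psi_\tau|^2+V|\nabla_\omega\psi|^2+|\psi|^2.$$
Since $|\psi_t|+|\psi_r|\lesssim re^{-2y}(|\psi_y|+|\psi_\tau|)$, inequality (15) gives
$$|P\psi|^2\lesssim r^{-4}e[\psi].\tag{21}$$

Let $\varphi=\lambda(y+e^{-y})$ with $\lambda$ large. Then $\varphi'$ is comparable to $\lambda$, and $\varphi''=\varphi''''\gtrsim\lambda/r$. All integrals below are taken with respect to $dy\,d\tau\,d\omega$.

For $f\in C_0^\infty(\{y>y_0\})$ and $g=e^\varphi f$, we have $e^\varphi Pf=P_1g+P_2g$, where
$$P_1=P+\varphi'^2,\qquad P_2=-2\varphi'\partial_y-\varphi''.$$
Integration by parts gives
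$$2\int P_1g\cdot P_2g=\int4\varphi''|g_y|^2+(4\varphi'^2\varphi''-\varphi'''')|g|^2+\frac{4\varphi'V}{r}|\nabla_\omega g|^2.$$
Consequently
$$\int|P_1g|^2+\int\frac\lambda r\big(|g_y|^2+V|\nabla_\omega g|^2+\lambda^2|g|^2\big)\lesssim\int e^{2\varphi}|Pf|^2.$$
To recover $g_\tau$, put $k=\lambda/r$ and use
$$\int k\,g\cdot P_1g=\int k\big(|g_\tau|^2-|g_y|^2-V|\nabla_\omega g|^2+\varphi'^2|g|^2\big)+\tfrac12\int(k_{yy}-k_{\tau\tau})|g|^2.$$
Here $|k_{yy}|+|k_{\tau\tau}|\lesssim k$ and $k^2\lesssim\lambda k$. We conclude that
$$\lambda\int r^{-1}e^{2\varphi}e[f]\lesssim\int e^{2\varphi}|Pf|^2.\tag{22}$$

By mollifying $f/r$ in $(t,x)$, (22) extends to compactly supported $f\in H^1$ with $Pf\in L^2$. All the weights grow at most polynomially in $r$. Cutting off at large $r$, we may therefore take $f=\chi(y)\psi$, where $\chi=0$ near $y\le y_0$ and $\chi=1$ for $y\ge2y_0$.

For large $\lambda$, the term coming from (21) is absorbed on the left. The commutator terms are supported in $y\le2y_0$, and $\varphi$ is increasing. Hence $\lambda\int_{y>2y_0}r^{-1}e[\psi]$ stays bounded as $\lambda\to\infty$, so $\psi=0$ for $y>2y_0$.

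As $y_0$ is arbitrary, $W=0$ on $\Omega$, which contains $\{t=0,\ x\neq0\}$. The base point was arbitrary, so $W=0$. ∎

### 5.4 Proof of Proposition 3

Let $a_*$ be the supremum of the orders of $W$. It is finite by Lemma 5. Lemma 4 with $\gamma=-1$ gives $a_*\ge\frac12$.

Fix $p$ on the curve. Suppose that $b_j(p)\in\mathcal P_j$ for all $j\le a_*-\frac32$. Then Lemma 4, with $\gamma$ slightly larger than $a_*-\frac32$, gives an order greater than $a_*$, which is impossible. So there is a first index $k\le a_*-\frac32$ with $b_k(p)\notin\mathcal P_k$.

Since $k+1<a_*+\frac12$, the expansion (19) holds with some $\gamma>k+1$. By (20), for every $q$ on the curve,
$$b_k(q)\equiv b_k(p)\pmod{\mathcal P_k},\qquad b_{k+1}(q)\equiv b_{k+1}(p)+i\sigma(q-p)\,b_k(p)\pmod{\mathcal P_{k+1}}.\tag{23}$$
Define the linear map
$$\Lambda:\mathbb R^4\to L^\infty(S^2)/\mathcal P_{k+1},\qquad\Lambda(Y)=\sigma(Y)\,b_k(p).$$
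The coefficients $b_{k+1}(q)$ are uniformly bounded, so (23) shows that $\Lambda(q-p)$ is bounded along the curve.

*The map $\Lambda$ is injective on spatial vectors.* Otherwise, after a rotation, $\omega_3b_k(p)=P\in\mathcal P_{k+1}$. Since $b_k(p)$ is bounded, $P$ vanishes on the equator $\omega_3=0$. On the sphere we may write
$$P=P'(\omega_1,\omega_3)+\omega_2P''(\omega_1,\omega_3),\qquad\deg P'\le k+1,\quad\deg P''\le k.$$
Using both signs of $\omega_2$, we see that $P'$ and $P''$ vanish for $\omega_3=0$. Both are thus divisible by $\omega_3$. This gives $b_k(p)\in\mathcal P_k$, a contradiction.

The curve is unbounded, so $\Lambda$ has a nontrivial kernel. The kernel is therefore spanned by a vector $(1,\ell)$. Injectivity on spatial vectors gives
$$|x(t)-x(t_p)-\ell(t-t_p)|\lesssim\|\Lambda((t,x(t))-p)\|\lesssim1.$$
Thus $x(t)=\ell t+O(1)$, and $|\ell|\le c_0$.

For the second assertion we may take $x(t)=\ell t$, since this changes $d$ only by a bounded factor. We define $k$ as above, with $p=0$. Suppose that the averages tend to $0$. Then
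$$T^{-1}\int_0^TZ_{(s,s\ell)}\,ds\to0\quad\text{in }L^2(\rho^2d\rho\,d\omega).$$
Average (19) in $s$. Along a sequence $T\to\infty$, the averaged coefficients have weak-$*$ limits $\bar b_j\in L^\infty(S^2)$. These satisfy $\sum_{j\le k}\rho^j\bar b_j=O(|\rho|^{k+1})$, so $\bar b_k=0$.

On the other hand, by (23) all the averages of $b_k$ lie in the finite dimensional affine space $b_k(p)+\mathcal P_k$. This space is weak-$*$ closed and does not contain $0$, a contradiction. ∎

## 6. Proof of the Main Theorems

### 6.1 Proof of Theorem 3

Let $U\ne0$ be compact, and choose $x(t)$ as in Proposition 2. By (5) and (10), $U$ satisfies (15). Proposition 3 gives $x(t)=\ell t+O(1)$ with $|\ell|<1$.

The function $W=(\partial_t+\ell\cdot\nabla)U$ is nonradiative by Proposition 2. It solves
$$\Box W=G_p\cdot\partial W+G_u\,W,\qquad|G_p|\lesssim d^{-3},\quad|G_u|\lesssim d^{-4},$$
where $G_u$ and $G_p$ are the derivatives of $G$ in its two arguments. So $W$ satisfies (15) as well. Moreover,
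$$\frac1T\int_0^T\partial W(s,\cdot+s\ell)\,ds=\frac{\partial U(T,\cdot+T\ell)-\partial U(0,\cdot)}{T}\to0\quad\text{in }L^2.$$
By Proposition 3, $W=0$. Hence $U(t,x)=U(0,x-\ell t)$. ∎

### 6.2 Proof of Theorem 2

Consider sequences $t_n\to\infty$ and mutually diverging points $x_{1,n},\dots,x_{J,n}$ such that each $u(t_n+\cdot,x_{j,n}+\cdot)$ converges to a nonzero traveling wave $U_j$. Let $\ell_j$ be its velocity. By (9), $J\le M^2/\eta_0^2$. Choose such sequences with $J$ maximal. If $u$ does not scatter, then $J\ge1$ by Proposition 1 and Theorem 3.

Let $V$ be a subsequential limit of $u(t_n+\cdot,y_n+\cdot)$, where $y_n$ diverges from every $x_{j,n}$. *Then $V$ scatters.* Otherwise some translates $V(s_k+\cdot,z_k+\cdot)$, with $s_k\to\infty$, converge to a nonzero traveling wave. Take $n_k$ increasing fast enough. The times $t_{n_k}+s_k$, with centers $x_{j,n_k}+s_k\ell_j$ and $y_{n_k}+z_k$, then produce $J+1$ traveling waves. This contradicts maximality.

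Fix $\epsilon>0$, and take $\eta$ from Lemma 1(b). Pass to a subsequence that carries a maximal family of such limits $V_1,\dots,V_K$ with mutually diverging centers and $\|\partial V_i(0)\|_2>\eta$. There are at most $M^2/\eta^2$ of them. By Lemma 1(b), any limit whose center diverges from all the chosen centers has $|\partial V|\le\epsilon$ for $t\ge0$.

Since the $V_i$ scatter, there is $s\ge0$ with $\|\partial V_i(s)\|_\infty\le\epsilon$ for every $i$. Evaluating at points where the supremum is nearly attained, we obtain
$$\limsup_{n\to\infty}\Big\|\partial u(t_n+s)-\sum_j\partial U_j(0,\cdot-x_{j,n}-s\ell_j)\Big\|_\infty\le\epsilon$$
along this subsequence. A diagonal argument as $\epsilon\to0$ proves the theorem for $q=\infty$. The other exponents follow by interpolation with the $L^2$ bound. ∎

### 6.3 Proof of Theorem 1

*Reduction.* An $M$-bounded solution satisfies $|\Phi|\le CM$. Let $\mathcal R=O(|p|^4)$ be the nonquadratic part of $\mathcal N$. The function $u=(1-e^{-\kappa\Phi})/\kappa$ solves
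$$\Box u=(1-\kappa u)\,\mathcal R\big(\partial u/(1-\kappa u)\big).$$
Multiply the right side by a cutoff in $u$ that is supported in $\{1-\kappa u>0\}$ and equals $1$ on the image of $[-CM-1,CM+1]$. We obtain a scalar equation (4) that depends only on $M$ and $\mathcal N$. In this range, the substitution and its inverse are Lipschitz on bounded sets for the norm $\|\partial\,\cdot\,\|_{H^2}$.

*Scattering.* The profile $Q$ of a scalar traveling wave is $C^2$ by elliptic regularity, and it tends to $0$ at infinity. It solves
$$(\delta_{ij}-\ell_i\ell_j)\,\partial_i\partial_jQ=b\cdot\nabla Q$$
with a bounded coefficient $b$, because $|G|\lesssim|\nabla Q|$. Since $|\ell|<1$, the strong maximum principle gives $Q=0$. By Proposition 1 and Theorem 3, every bounded solution on $[0,\infty)$ therefore scatters.

If $\mu(u;[0,\infty))$ were not bounded in terms of $M$, Lemma 2 would produce a bounded solution that does not scatter. Hence $\mu(u;[0,\infty))\le C(M)$.

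Finally, $\|\partial u(t)\|_\infty\to0$, and $\|u\|_\infty\lesssim\|u\|_6^{2/3}\|\nabla u\|_\infty^{1/3}\to0$. It follows that $\partial\Phi-\partial u=\kappa u\,\partial u/(1-\kappa u)$ tends to $0$ in $H^2$. This proves part 1.

*Stability.* Put
$$\|\phi\|_I=\|\partial\phi\|_{L^\infty(I;H^2)}+\|\partial\phi\|_{L^3(I;L^\infty)}.$$
We use two product estimates. First, $\|fg\|_{H^2}\lesssim\|f\|_\infty\|g\|_{H^2}+\|g\|_\infty\|f\|_{H^2}$. Second, bounded functions with gradient in $H^1$ are multipliers on $H^2$.

Suppose that $\|\phi\|_I\le1$, and put $m=\|\partial u\|_\infty+\|\partial\phi\|_\infty$. The product estimates give
$$\|G(u+\phi,\partial u+\partial\phi)-G(u,\partial u)\|_{H^2}\lesssim m^3\|\partial\phi\|_{H^2}+m^2\|\partial\phi\|_\infty.$$
Suppose also that $u+\phi$ is a solution and that $I=[t_0,t_1]$ has $\mu(u;I)\le1$. Then the energy estimate and (7) give
$$\|\phi\|_I\lesssim\|\partial\phi(t_0)\|_{H^2}+\big(\mu(u;I)^{1/3}+\|\phi\|_I\big)^2\|\phi\|_I.$$
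Divide $[0,\infty)$ into intervals on which $\mu(u;\cdot)$ is small. Their number is bounded in terms of $M$. For small data, a continuity argument on each interval yields global existence and $\|\phi\|_{[0,\infty)}\lesssim\|\partial\phi(0)\|_{H^2}$. In particular $u+\phi$ stays in the range where the cutoff equals $1$. This proves part 2.

*Decay.* Let the data be in $C_0^\infty$. Then $u$ is smooth, with compact support at each time. We show by induction on $|k|$ that $\|\Gamma^ku\|_{[0,\infty)}<\infty$. The case $k=0$ is part 1. For $|k|\geq1$, commuting the equation gives
$$\Box\Gamma^ku=G_p\cdot\partial\Gamma^ku+G_u\,\Gamma^ku+F_k.$$
Each term of $F_k$ is a smooth function of $(u,\partial u)$ times a product of factors $\Gamma^iu$ and $\partial\Gamma^ju$ with $|i|,|j|<|k|$. At least four of the factors are of the second kind. By the induction hypothesis and the product estimates, $F_k\in L^1([0,\infty);H^2)$. The other two terms are absorbed on the same intervals as in the stability argument. This closes the induction.

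The Klainerman–Sobolev inequality [16],
$$(1+t+|x|)(1+|t-|x||)^{1/2}|f(t,x)|\lesssim\sum_{|k|\le2}\|\Gamma^kf(t)\|_2,$$
now gives (3) for $u$. The functions $\Gamma^ku$ are bounded, so the chain rule gives (3) for $\Phi$. ∎
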